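# A non-existence theorem for local isometric immersions of ultradifferentiable surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal C^M$ be a Denjoy–Carleman class which is not quasianalytic. We prove that $\mathcal C^M$ contains a Riemannian metric near $0\in\mathbb R^2$ such that no neighborhood of $0$ has a $C^2$ isometric immersion in $\mathbb R^3$. In particular, the Janet–Cartan theorem fails for Gevrey metrics of every order greater than $1$. We also prove that its uniform version fails in every regular class larger than the analytic one, quasianalytic or not. Both results follow from an instability theorem for real analytic metrics.

**Contents**

- Introduction
- 1 Isometric immersions
- 2 Linear operators of mixed type
- 3 Instability theorem
- 4 Ultradifferentiable metrics
- References

## Introduction

The question whether a two-dimensional Riemannian metric $g$ is locally induced by an immersion in $\mathbb R^3$ goes back to L. Schläfli. M. Janet ([J26]) and É. Cartan ([C27]) gave a positive answer for real analytic metrics. For smooth metrics, the known existence theorems require hypotheses on the Gauss curvature $K$. The case $K\neq0$ is classical. C.-S. Lin treated $K\geq0$ in [L85] and $dK\neq0$ in [L86]. M. Khuri ([K07]) treated critical zeros where the Hessian of $K$ has a negative eigenvalue. Q. Han and M. Khuri ([HK10]) treated finite order vanishing when the zero set consists of two transversal curves. The book [HH06] surveys the subject.

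In the other direction, A. V. Pogorelov ([P71]) found a $C^{2,1}$ metric without local $C^2$ immersions, and N. Nadirashvili and Y. Yuan proposed smooth examples in [NY02]. The recent preprint [O26] constructs a smooth metric without smooth local immersions, and [X26] excludes $C^2$ immersions as well. The metrics of [O26] and [X26] are Euclidean to infinite order at the bad point.

These results leave a gap between $C^\omega$ and $C^\infty$, which is measured by the Denjoy–Carleman classes $\mathcal C^M$. Gevrey regularity restores solvability for many degenerate equations, for instance weakly hyperbolic ones, and one may ask whether it does so here. To our knowledge, no counterexample was known in any Gevrey class.

Here we show that it does not. Our main tool is an instability theorem. Consider an analytic metric whose curvature is negative on a suitably small oval and positive around it. We prove that it is a limit, uniformly on a fixed complex neighborhood, of analytic metrics having no immersion with prescribed bounds. We draw two consequences.

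The first one is Theorem 4.3.1: *every non-quasianalytic class $\mathcal C^M$ contains a metric with no $C^2$ isometric immersion in $\mathbb R^3$ near the origin.* One metric can be taken in all the Gevrey classes of order greater than $1$. Its curvature vanishes to order exactly two, with positive semidefinite Hessian of rank one.

The second one concerns the uniform form of the Janet–Cartan theorem, in which the size of the neighborhood and the $C^3$ norm of the immersion are controlled by the $\mathcal C^M$ norm of the metric. Theorem 4.4.1 says that *among regular classes, this form holds only in the analytic one.* We do not decide here whether each individual quasianalytic metric has a local immersion.

Our obstruction is akin to C. Morawetz's non-existence theorem for transonic flows ([Mo56]), and we use a multiplier identity of her type. We combine it with a metric entropy count, like the one N. Mandache used for inverse problems in [Ma01]. The count allows exponentially small perturbations, which is what the classes $\mathcal C^M$ require. The accumulation of obstructions at a point already appears in [P71] and [NY02].

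The paper has four sections.

In **Section 1** we reduce the immersion problem to a scalar equation in divergence form, by a partial Legendre transform.

In **Section 2** we prove two estimates for linear operators with Lipschitz coefficients, and we exhibit metrics to which both apply.

In **Section 3** we prove the instability theorem.

In **Section 4** we recall some facts on Denjoy–Carleman classes and derive the two consequences.

## 1 Isometric immersions

The first subsection fixes the notation and a closed class of immersions. The second one attaches to such an immersion a solution of a scalar equation. All metrics are $C^\infty$, and $D_r$ is the open disc of radius $r$ centered at $0$.

### 1.1 Review on immersions of low regularity

Let $g$ be a metric on the closure of a coordinate disc or square $V$. Let $F:V\to\mathbb R^3$ be an isometric immersion of class $C^{1,1}$, with continuous unit normal $N$ and second fundamental form $\mathrm{II}$. Differentiating $\langle\partial_iF,\partial_jF\rangle=g_{ij}$ gives
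$$\nabla^2F=\mathrm{II}\cdot N\qquad\text{almost everywhere.}\tag{1.1}$$
If $F$ is $C^2$, the Gauss equation $\det \mathrm{II}=K\det g$ holds at every point (see [HW50]).

**Definition 1.1.1.** Let $T$ be a smooth vector field and $a\geq1$. We call $F$ *$a$-admissible for $T$* if, for one of the two choices of $N$, one has $|\mathrm{II}|_g\leq a$ and $\mathrm{II}(T,T)\geq1/a$ almost everywhere.

**Lemma 1.1.2.** *The metrics for which $V$ has an $a$-admissible immersion form a closed set for the $C^1$ topology.*

*Proof.* Let $g_i\to g$, with $a$-admissible immersions $F_i$ vanishing at a given point. By (1.1) they are bounded in $C^{1,1}$. A subsequence converges in $C^1$, with weak-$*$ convergence of the second derivatives and uniform convergence of the normals. Hence the forms $\mathrm{II}_i$ converge weak-$*$. The two conditions are convex, so they pass to the limit. $\square$

The *Fermi coordinates* of $g$ at $p$, in the direction $T(p)\ne0$, are the coordinates centered at $p$ in which $\partial_x=T/|T|$ at $p$ and
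$$g=dx^2+G(x,y)^2dy^2,\qquad G(0,y)=1,\quad G_x(0,y)=0 .$$
We fix an orientation to make them unique. They depend continuously on $g$, and they are analytic if $g$ is. For any $G>0$, the curvature of $dx^2+G^2dy^2$ is $K=-G_{xx}/G$.

### 1.2 The partial Legendre transform

Write $z=(s,t)$. Let $L\geq1$ and $0<r\leq1/(10L)$. Denote by $\mathcal W(L,r)$ the set of $w\in C^{1,1}(\overline D_r)$ such that
$$w(0)=0,\quad\nabla w(0)=0,\quad 1/L\leq w_{ss}\leq L,\quad |w_{st}|\leq L,\quad|w_{tt}|\leq L .$$
This set is convex, and compact in $C^1$. For $w\in\mathcal W(L,r)$, we have at each point
$$w_s=\sigma s+\tau t\quad\text{with }1/L\leq\sigma\leq L,\ |\tau|\leq L,\qquad\text{hence}\quad |z|^2\leq3L^4(w_s^2+t^2).\tag{1.2}$$

Let $G>1/2$ be smooth near $[-2Lr,2Lr]^2$. For $\xi=(x,v)$ in this square, with $G$ evaluated at $(x,t)$, set
$$H=\sqrt{(1-s^2)G^2-v^2},\qquad \mathbf a_G(z,\xi)=\Big(-\frac{GG_x}{H},\ \frac{v}{(1-s^2)H}\Big).$$
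Then $\mathbf a_G$ is the $\xi$-gradient of $-H/(1-s^2)$. So $B_G=\partial_\xi\mathbf a_G$ is symmetric, and differentiation gives
$$B_{11}=\frac{KG^2}{H}+\frac{G_x^2v^2}{H^3},\quad B_{12}=-\frac{vGG_x}{H^3},\quad B_{22}=\frac{G^2}{H^3},\quad\det B_G=\frac{KG^4}{H^4}.\tag{1.3}$$
We consider the equation
$$\operatorname{div}\big(\mathbf a_G(z,\nabla w(z))\big)=0.\tag{$E_G$}$$

**Proposition 1.2.1.** *Given $a\geq1$ and $\ell>0$, there exist $L$ and $r_0$ with the following property. Assume $1/2<G<2$ and $|\nabla G|<1$ on $[-\ell,\ell]^2$. If $dx^2+G^2dy^2$ has an immersion of this square which is $a$-admissible for $\partial_x$, then $(E_G)$ has a solution in $\mathcal W(L,r)$ for every $r\leq r_0$.*

*Proof.* Set $e_1=F_x$ and $e_2=F_y/G$. After an isometry of $\mathbb R^3$, we have $F(0)=0$ and $(e_1,e_2,N)$ is the standard basis at $0$. Let $u,s,q,\nu$ be the third components of $F,e_1,e_2,N$. Thus $s=u_x$, $q=u_y/G$ and $s^2+q^2+\nu^2=1$.

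By (1.1) the frame has a Lipschitz constant depending only on $a$. On a smaller square, depending only on $a$ and $\ell$, both $\nu$ and the first component of $e_1$ exceed $1/2$. The $x$-lines are geodesics, so on this square
$$u_{xx}=\mathrm{II}(\partial_x,\partial_x)\,\nu\geq1/(2a).$$
Hence $(x,y)\mapsto(s,t)=(u_x,y)$ is bi-Lipschitz and its image contains a disc $\overline D_{r_0}$, with constants depending only on $a$ and $\ell$. The function $w=xs-u$ satisfies $dw=x\,ds-u_y\,dt$. It therefore belongs to $\mathcal W(L,r_0)$ for a suitable $L$, after shrinking $r_0$.

We have $de_1=\omega e_2+\mu N$, where $\omega=G_x\,dy$ and $\mu$ is a bounded $1$-form. In particular $ds=q\omega+\nu\mu$. Let $\theta$ be the polar angle of the horizontal projection of $e_1$. It is Lipschitz, and $(1-s^2)d\theta$ is the third component of $e_1\times de_1=\omega N-\mu e_2$. Eliminating $\mu$, and using $w_t=-qG$ and $H=G\nu$, we get
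$$d\theta=\frac{\omega}{\nu}-\frac{q\,ds}{(1-s^2)\nu}=\frac{GG_x}{H}\,dt+\frac{w_t}{(1-s^2)H}\,ds .$$
The closedness of this form is $(E_G)$. $\square$

## 2 Linear operators of mixed type

The first subsection contains a multiplier identity on the whole disc. The second one contains estimates near a hyperbolic point. The third one describes metrics for which both are available. In the first two subsections $B$ is a symmetric Lipschitz matrix on $D_r$. We write $\|\cdot\|$ for $L^2$ norms and $\|h\|_{1,2}=\int\|h(\cdot,t)\|\,dt$.

### 2.1 A multiplier identity

Set $\beta=1/(4L^4)$ and $Z=s\partial_s+(1-\beta)t\partial_t$. Let $Q(B)$ be the symmetric matrix with entries
$$Q_{11}=ZB_{11}-\beta B_{11},\qquad Q_{12}=ZB_{12},\qquad Q_{22}=ZB_{22}+\beta B_{22}.$$

**Lemma 2.1.1.** *For $U\in C^{1,1}(D_r)$ with compact support,*
$$2\int\operatorname{div}(B\nabla U)\,ZU=\int Q(B)\nabla U\cdot\nabla U .$$

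*Proof.* Let $\Theta=\operatorname{diag}(1,1-\beta)$. The left side equals $-2\int B\nabla U\cdot(Z\nabla U+\Theta\nabla U)$. Moreover,
$$2B\nabla U\cdot Z\nabla U=Z(B\nabla U\cdot\nabla U)-(ZB)\nabla U\cdot\nabla U .$$
Since $\operatorname{div}Z=2-\beta$, one more integration by parts produces the matrix $ZB+(2-\beta)B-B\Theta-\Theta B$, which is $Q(B)$. $\square$

### 2.2 Estimates along the characteristics

**Lemma 2.2.1.** *Assume $\|B\|_{C^{0,1}}\leq C_0$, $B_{22}(0)\geq1/C_0$ and $\det B(0)\leq-1/C_0$. There exist $r_1,C>0$, depending only on $C_0$ and $r$, and a $C$-bi-Lipschitz map*
$$(-r_1,r_1)^2\longrightarrow D_{r/2},\qquad(\alpha,t)\longmapsto(S(\alpha,t),t),\qquad S(\alpha,0)=\alpha,$$
*with the following properties. Let $0\leq\vartheta\leq1$ be a fixed cutoff supported in $(-r_1,r_1)$ and equal to $1$ on $(-r_1/2,r_1/2)$. Let $U\in C^{1,1}(D_r)$ satisfy $\operatorname{div}(B\nabla U)=h$ on $D_{r/2}$. Then*

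(i) *$\|\nabla U(\cdot,t)\|_{L^2(|s|<r_1/C)}\leq C\big(\|\nabla U\|+\|h\|_{1,2}\big)$ for $|t|<r_1/C$;*

(ii) *the function $I(\alpha)=\int\vartheta(t)\,\dfrac{h}{B_{22}}(S(\alpha,t),t)\,dt$ satisfies $\|I\|\leq C\|\nabla U\|$.*

*Proof.* Near $0$, the functions $\mu^\pm=(B_{12}\pm\sqrt{-\det B})/B_{22}$ are Lipschitz and $\mu^+-\mu^-$ is bounded below. Almost everywhere we have
$$(\partial_t+\mu^\pm\partial_s)(U_t+\mu^\mp U_s)=h/B_{22}+O(|\nabla U|).$$
Let $S^\pm$ solve $\partial_tS^\pm=\mu^\pm(S^\pm,t)$ with $S^\pm(\alpha,0)=\alpha$. By Gronwall's lemma, the maps $(S^\pm,t)$ are bi-Lipschitz on a small square. The functions $V^\pm(\alpha,t)=(U_t+\mu^\mp U_s)(S^\pm(\alpha,t),t)$ are Lipschitz, and
$$\partial_t(\vartheta V^\pm)=\big(\vartheta h/B_{22}+O(|\nabla U|)\big)(S^\pm,t).$$
Integrating over all $t$ gives (ii), with $S=S^+$. Integrating up to $t$ bounds $\|V^\pm(\cdot,t)\|$ by the right side of (i). The two functions $U_t+\mu^\pm U_s$ control $\nabla U$, so (i) follows. $\square$

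### 2.3 Islands

**Definition 2.3.1.** We say that $G$ has an *island of type $(L,r)$* if there is $c>0$ such that, for every $w\in\mathcal W(L,r)$:

(a) $Q\big(B_G(z,\nabla w(z))\big)\geq c\,\mathrm{Id}$ almost everywhere in $D_r$;

(b) $K(w_s(z),t)\geq c$ for $r/4\leq|z|\leq r$;

(c) $K(0)\leq-c$.

These conditions persist, with $c/2$ in place of $c$, under $C^3$-small perturbations of $G$. By (1.3), the equation $(E_G)$ is then uniformly elliptic on the annulus in (b) and hyperbolic at $0$.

**Proposition 2.3.2.** *Let $\kappa>0$ and $0<\eta\leq1/(28L^6)$. Let $G$ be in Fermi form on $[-\ell,\ell]^2$, with $G>1/2$ and $\|G\|_{C^5}\leq C_0$. Assume that the Taylor polynomial of order two of $K$ at $0$ is*
$$\kappa(y^2+\eta x^2)-\varepsilon^2 .\tag{2.1}$$
*If $r$ is small in terms of $\kappa,\eta,L,\ell,C_0$, and $\varepsilon>0$ is small in terms of these and $r$, then $G$ has an island of type $(L,r)$.*

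*Proof.* Let $w\in\mathcal W(L,r)$, $x=w_s$ and $v=w_t$. The functions $v$ and $G_x(x,t)$ are Lipschitz and vanish at $0$. The functions $G$ and $H$ are Lipschitz and equal $1$ at $0$. So (1.3) and (2.1) give
$$Q_{11}=\kappa(2-3\beta)t^2+\kappa\eta(2x\,Zx-\beta x^2)+\beta\varepsilon^2+O(|z|^3+\varepsilon^2|z|),$$
$$Q_{12}=O(|z|^2),\qquad Q_{22}=\beta+O(|z|).$$
The implied constants are independent of $w$, $r$ and $\varepsilon\leq1$.

Both $x$ and $Zx=sw_{ss}+(1-\beta)tw_{st}$ have the form (1.2). Therefore
$$x\,Zx\geq\frac{s^2}{L^2}-2L^2|st|-L^2t^2\geq\frac{s^2}{2L^2}-3L^6t^2,\qquad\beta x^2\leq\frac{|z|^2}{2L^2}.$$
Thus $2x\,Zx-\beta x^2\geq s^2/(2L^2)-7L^6t^2$. Since $2-3\beta-7L^6\eta\geq1$, we obtain for small $r$
$$Q_{11}\geq\frac{\kappa\eta}{4L^2}|z|^2+\frac{\beta\varepsilon^2}{2},\qquad Q_{22}\geq\frac\beta2,\qquad Q_{12}^2\leq\frac14Q_{11}Q_{22}.$$
This proves (a). By (1.2),
$$K(x,t)\geq\frac{\kappa\eta}{3L^4}|z|^2-\varepsilon^2-C|z|^3,$$
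which gives (b) when first $r$ and then $\varepsilon$ is small. Finally $K(0)=-\varepsilon^2$. $\square$

## 3 Instability theorem

The first subsection states the theorem and introduces a large finite family of perturbations. In the second one we show that, if all of them admit solutions, then two solutions almost coincide on two circles in the elliptic region. In the third one we show that the difference of these solutions contradicts Section 2.

### 3.1 Statement and a family of perturbations

**Theorem 3.1.1.** *Let $G$ be real analytic, with an island of type $(L,r)$. There exist $R>0$ and entire functions $\varphi_n$ on $\mathbb C^2$, real on $\mathbb R^2$, such that*

(i) *$\varphi_n\to0$ uniformly on $\{|\operatorname{Im}x|\leq R,\ |\operatorname{Im}y|\leq R\}$;*

(ii) *$(E_{G+\varphi_n})$ has no solution in $\mathcal W(L,r)$.*

The proof uses a large parameter $A\geq1$ and small parameters $\rho,\gamma>0$, chosen in this order. The constants $c,C$ depend only on $G,L,r$. All assertions are made for large integers $n$, with a threshold which may depend on $A,\rho,\gamma$. Set
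$$\lambda=n/\rho,\qquad\delta=e^{-\gamma\lambda},$$
$$\chi(x)=\sqrt{\lambda/\pi}\int_{-\rho}^{\rho}e^{-\lambda(x-u)^2}du,\qquad b(y)=\Big(\frac{\sin A\lambda y}{A\lambda y}\Big)^4\chi(y).$$
For $d=(d_j)_{n<j\leq2n}\in\mathbb R^n$, set
$$P_d(x)=\chi(x)\sum_jd_j\cos(2\pi jx/\rho),\qquad\varphi^d(x,y)=P_d(x)\,b(y).$$
Let $\mathcal D=(\delta^2\mathbb Z\cap[0,\delta])^n$. This set has at least $\delta^{-n}$ elements.

We have $|\chi(x+ix')|\leq e^{\lambda x'^2}\chi(x)$ and $\chi(x)\leq e^{-\lambda(|x|-\rho)_+^2}$ for real $x,x'$. Hence, for $d\in\mathcal D$ and $|\operatorname{Im}x|,|\operatorname{Im}y|\leq R\leq1$,
$$|\varphi^d(x,y)|\leq n\delta\exp\Big((4\pi+4A+2)R\lambda-\lambda\operatorname{dist}\big(\operatorname{Re}(x,y),[-\rho,\rho]^2\big)^2\Big).\tag{3.1}$$
If $(4\pi+4A+2)R<\gamma$, the right side tends to $0$. Thus any choice of $\varphi_n$ among the $\varphi^d$, $d\in\mathcal D$, satisfies (i). In particular all the functions $G+\varphi^d$ have islands of type $(L,r)$, with uniform constants.

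It remains to find $d\in\mathcal D$ satisfying (ii). **From now on we suppose that $(E_{G+\varphi^d})$ has a solution $w^d\in\mathcal W(L,r)$ for every $d\in\mathcal D$**, and we seek a contradiction.

**Lemma 3.1.2.** *Let $d\in\mathbb R^n$, $P=P_d$ and $m=\rho^{1/2}|d|$, where $|d|$ is the Euclidean norm. Then*
$$\|P^{(k)}\|_{L^2(\mathbb R)}\leq C\lambda^km\quad(k\leq3),\qquad\|P''\|_{L^2(-\rho/2,\rho/2)}\geq c\lambda^2m,$$
$$\frac c{A\lambda}\leq\int_{|y|<\rho/2}b\leq\int b\leq\frac C{A\lambda},\qquad\int|y|\,b\leq\frac C{(A\lambda)^2},\qquad\int|b'|\leq C .$$
*Outside $[-2\rho,2\rho]^2$, the derivatives of $\varphi^d$ of order at most $2$ are bounded by $m$.*

*Proof.* The frequencies of the cosine sum lie between $2\pi\lambda$ and $4\pi\lambda$. By Parseval's identity, the $L^2$ norm of its $k$-th derivative on any interval of length $\rho$ is comparable to $\lambda^km$. We have $|\chi^{(k)}|\leq C\lambda^{k/2}$, and $\chi\geq1/2$ on $[-\rho/2,\rho/2]$. For $|x|\geq2\rho$ and $k\le3$ we have $|\chi^{(k)}(x)|\leq e^{-\lambda(|x|-\rho)^2/2}$. Leibniz's rule gives the assertions on $P$ and $\varphi^d$. Those on $b$ follow by scaling, since $\int|\chi'|\leq2$. $\square$

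### 3.2 Counting solutions in the elliptic region

Let $\mathcal A=\{r/2\leq|z|\leq3r/4\}$. We need analyticity of the $w^d$ on $\partial\mathcal A$, uniformly in $d$ and $n$. We obtain it by the well-known device of introducing a parameter (compare [A90]).

**Lemma 3.2.1.** *If $\rho$ is small in terms of $L$ and $r$, there exist $\tau_0,C_1>0$, depending only on $G,L,r,A$, such that the $k$-th Fourier coefficient of $w^d$ on each circle of $\partial\mathcal A$ has modulus at most $C_1e^{-\tau_0|k|}$.*

*Proof.* By (1.2), the points $(w_s(z),t)$, with $w\in\mathcal W(L,r)$ and $r/4\leq|z|\leq r$, form a compact set at positive distance from $0$. Use (3.1) with only $\delta\leq1$. It shows that $\varphi^d\to0$ uniformly on a complex neighborhood of this set, independent of $\rho$ and $\gamma$.

On the annulus $r/4<|z|<r$, the function $w=w^d$ solves almost everywhere a uniformly elliptic equation $\sum B_{ij}w_{ij}=f$, with $B$ and $f$ uniformly Lipschitz. By interior regularity and Schauder estimates ([GT01, Chapters 6 and 9]), $w$ is smooth there, with uniform $C^3$ bounds on $\mathcal A'=\{r/3\leq|z|\leq5r/6\}$.

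Let $\zeta$ be a radial cutoff, equal to $1$ on $\mathcal A$ and to $0$ near $\partial\mathcal A'$. Let $\Phi_\tau(z)$ be the image of $z$ by the rotation of angle $\tau\zeta(z)$. Denote by $\mathcal E$ the left side of $(E_{G+\varphi^d})$. For $u\in C^{2,1/2}(\mathcal A')$ vanishing on $\partial\mathcal A'$, set
$$\mathcal F(\tau,u)=\mathcal E\big((w+u)\circ\Phi_\tau^{-1}\big)\circ\Phi_\tau\in C^{0,1/2}(\mathcal A').$$
By the chain rule, its value at $z$ is a function of $z$, $\tau$ and the $2$-jet of $w+u$ at $z$. This function is holomorphic in $\tau$ and in the jet. By the first paragraph, $\mathcal F$ extends to a holomorphic map on a complex ball about $(0,0)$, with uniform radius and uniform bound.

We have $\mathcal F(0,0)=0$ and $\partial_u\mathcal F(0,0)=\operatorname{div}(B\nabla\,\cdot)$. This operator has a uniformly bounded inverse, by the maximum principle and Schauder estimates. The implicit function theorem gives a bounded holomorphic solution $u(\tau)$ of $\mathcal F(\tau,u(\tau))=0$ for $|\tau|<2\tau_0$, with uniform constants.

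By local uniqueness, $w+u(\tau)=w\circ\Phi_\tau$ for small real $\tau$. So, on each circle of $\partial\mathcal A$, the $k$-th coefficient of $w+u(\tau)$ is $e^{ik\tau}$ times that of $w$. This identity extends to complex $\tau$. Take $\tau=\pm i\tau_0$. $\square$

We now set $\gamma=\rho\tau_0/300$.

**Lemma 3.2.2.** *There exist $d'\neq d''$ in $\mathcal D$ such that the restriction of $w^{d'}-w^{d''}$ to $\partial\mathcal A$ has $C^1$ norm at most $\delta^3$.*

*Proof.* Let $k_0=\lceil5\gamma\lambda/\tau_0\rceil=\lceil n/60\rceil$. The Fourier coefficients with $|k|\leq k_0$ on the two circles give at most $4(2k_0+1)$ bounded real numbers. Round each of them to a multiple of $\delta^4$. For large $n$ there are at most $\delta^{-5}$ outcomes for each number, and at most
$$\delta^{-20(2k_0+1)}<\delta^{-n}$$
outcomes in all. Hence two elements of $\mathcal D$ have the same outcome. By Lemma 3.2.1, the $C^1$ norm of the difference of their traces is $O(n^2\delta^4)$, which is at most $\delta^3$. $\square$

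### 3.3 End of the proof of Theorem 3.1.1

Take $d',d''$ from Lemma 3.2.2, and set
$$w=w^{d'},\quad W=w^{d'}-w^{d''},\quad G_1=G+\varphi^{d'},\quad G_2=G+\varphi^{d''}.$$
Then $\varphi=G_1-G_2=P(x)b(y)$, with $P=P_{d'-d''}$. The number $m=\rho^{1/2}|d'-d''|$ satisfies $m\geq\rho^{1/2}\delta^2\geq\delta^3$.

*(i) The equation for $W$.* Subtracting the two equations gives $\operatorname{div}(B\nabla W)=h$, where
$$B=\int_0^1B_{G_2}\big(z,\nabla w^{d''}+\theta\nabla W\big)\,d\theta,\qquad h=\operatorname{div}\big((\mathbf a_{G_2}-\mathbf a_{G_1})(z,\nabla w)\big).$$
The set $\mathcal W(L,r)$ is convex and $Q$ is linear. Hence $Q(B)\geq c\,\mathrm{Id}$, the matrix $B$ is uniformly elliptic on $\mathcal A$, and Lemma 2.2.1 applies with uniform constants.

Let $H_1$ be the function $H$ attached to $G_1$. Then
$$\mathbf a_{G_2}-\mathbf a_{G_1}=(\varphi_xG_1/H_1,\,0)+\varphi\,\mathbf b(z,\xi),$$
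with $\mathbf b$ bounded in $C^1$. Therefore
$$h=p\,P''(w_s)\,b(t)+h_1,\qquad|h_1|\leq C\,(|\varphi|+|\nabla\varphi|)(w_s,t),\tag{3.2}$$
where $p=w_{ss}G_1/H_1$ satisfies $c\leq p\leq C$. The map $s\mapsto w_s(s,t)$ is bi-Lipschitz, so Lemma 3.1.2 gives
$$\|h_1\|_{1,2}\leq Cm,\qquad\|h\|_{1,2}\leq C\lambda m.\tag{3.3}$$
It also gives $|h|\leq Cm$ outside $\Sigma=\{|w_s|\leq2\rho,\ |t|\leq2\rho\}$. By (1.2), $\Sigma\subset D_{C\rho}$. We take $\rho$ so small that $\Sigma$ misses $\mathcal A$ and lies in the square of Lemma 2.2.1 (i).

*(ii) An upper bound.* The energy estimate for the Dirichlet problem on $\mathcal A$ gives
$$\|W\|_{H^1(\mathcal A)}\leq C(\delta^3+m)\leq Cm .$$
Let $\zeta_0$ be a fixed cutoff, equal to $1$ on $D_{r/2}$ and supported in $D_{3r/4}$, and set $U=\zeta_0W$. Then $\operatorname{div}(B\nabla U)=\zeta_0h+e$, with $e$ supported in $\mathcal A$ and $\|e\|\leq Cm$.

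On $\Sigma$ we have $|ZU|\leq C\rho|\nabla U|$. Lemma 2.1.1, Lemma 2.2.1 (i) and (3.3) yield
$$\begin{aligned}c\|\nabla U\|^2&\leq C\rho\int_\Sigma|h||\nabla U|+Cm\|\nabla U\|\\&\leq C\rho\lambda m\big(\|\nabla U\|+\lambda m\big)+Cm\|\nabla U\|.\end{aligned}$$
Hence
$$\|\nabla U\|\leq C(\rho^{1/2}\lambda+1)\,m.\tag{3.4}$$

*(iii) A lower bound.* With $S$ as in Lemma 2.2.1, set $\hat x(\alpha,t)=w_s(S(\alpha,t),t)$. This function is Lipschitz, and bi-Lipschitz in $\alpha$ for each $t$. Integrating in $t$ and using Minkowski's inequality, we get
$$\|P''(\hat x(\cdot,t))-P''(\hat x(\cdot,0))\|\leq C|t|\,\|P'''\| .$$
For small $\rho$, the range of $\hat x(\cdot,0)$ contains $[-\rho/2,\rho/2]$, and $\vartheta=1$ on this interval.

Insert (3.2) in the definition of $I$, and replace $P''(\hat x(\alpha,t))$ by $P''(\hat x(\alpha,0))$. Since $b\geq0$ and $c\le p/B_{22}\le C$, we obtain
$$\begin{aligned}\|I\|&\geq c\|P''\|_{L^2(-\rho/2,\rho/2)}\int\vartheta b-C\|P'''\|\int|t|\,b-C\|h_1\|_{1,2}\\&\geq\Big(\frac cA-\frac C{A^2}\Big)\lambda m-Cm .\end{aligned}$$

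*(iv) Conclusion.* Combine this with Lemma 2.2.1 (ii) and (3.4), and divide by $\lambda m$:
$$\frac cA\leq\frac C{A^2}+C\rho^{1/2}+\frac C\lambda .$$
The constants do not depend on $A$, $\rho$ or $n$. Choose $A$ with $C/A^2\leq c/(4A)$, and then $\rho$ with $C\rho^{1/2}\leq c/(4A)$. For large $n$ we have a contradiction. $\square$

## 4 Ultradifferentiable metrics

The first subsection recalls what we need on Denjoy–Carleman classes. The second one introduces a model metric in which islands can be created. The last two subsections prove the results announced in the introduction.

### 4.1 Classical facts on Denjoy–Carleman classes

A *weight sequence* is a positive logarithmically convex sequence $M=(M_k)$ with $M_0=1$. For a function or a tensor $f$ on $\overline D_1$, set
$$\|f\|_M=\sup_\alpha\ \sup_{\overline D_1}\ |\partial^\alpha f|/M_{|\alpha|}.$$
The class $\mathcal C^M$ is defined by local bounds $|\partial^\alpha f|\leq C^{|\alpha|+1}M_{|\alpha|}$, so it contains every $f$ of finite norm. By the Denjoy–Carleman theorem, it is *non-quasianalytic* exactly when $\sum M_{k-1}/M_k<\infty$ (see [Hö90, §1.3]). The terms of this series decrease. Its convergence therefore implies $kM_{k-1}/M_k\to0$, and so
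$$(M_k/k!)^{1/k}\longrightarrow\infty.\tag{4.1}$$
We call $M$ *regular* if $M_k/k!$ is logarithmically convex. In that case either (4.1) holds, or $(M_k/k!)^{1/k}$ is bounded and $\mathcal C^M$ is the analytic class.

We say that $f_i\to0$ *analytically* on a compact set if the $f_i$ extend holomorphically to a common complex neighborhood and tend to $0$ uniformly there.

**Lemma 4.1.1.** (i) *Under (4.1), analytic convergence on $\overline D_1$ implies convergence for $\|\cdot\|_M$.*

(ii) *Let $M$ be non-quasianalytic and let $V\Subset V'\Subset D_1$ be discs. There is a cutoff $\zeta$, supported in $V'$ and equal to $1$ on $V$, such that $\|\zeta f_i\|_M\to0$ whenever $f_i\to0$ analytically on $\overline{V'}$.*

*Proof.* Cauchy's inequalities and (4.1) give $|\partial^\alpha f_i|\leq\epsilon_i2^{-|\alpha|}M_{|\alpha|}$, with $\epsilon_i\to0$. This proves (i).

For (ii), take a decreasing summable sequence $a_k$ with $a_kM_k/M_{k-1}\to\infty$. The infinite convolutions of [Hö90, §§1.3–1.4] give a cutoff with $|\partial^\alpha\zeta|\leq C^{k+1}/(a_1\cdots a_k)$ for $k=|\alpha|$. This is at most $C'2^{-k}M_k$. Conclude by Leibniz's rule and $M_jM_{k-j}\leq M_k$. $\square$

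### 4.2 The model metric

Let $\Gamma$ be a circle of radius $10$ through $0$. On $D_6$, let $Y$ be the signed distance to $\Gamma$, positive inside. Let $X$ be the arc length coordinate of the nearest point of $\Gamma$, with $X(0)=0$. The Euclidean metric is $g_E=(1-Y/10)^2dX^2+dY^2$. For small $\kappa>0$, set
$$g_0=f(Y)^2dX^2+dY^2,\qquad f''=-\kappa Y^2f,\quad f(0)=1,\quad f'(0)=-1/10 .$$
The curvature of $g_0$ is $K_0=\kappa Y^2$. As $\kappa\to0$, $g_0\to g_E$ analytically on $\overline D_5$. From now on, admissibility and Fermi coordinates refer to $T=\partial_X$.

Let $p\in V$ and $a\geq1$. Let $g$ be an analytic metric, written $dx^2+G^2dy^2$ in its Fermi coordinates at $p$. We call $g$ *unstable at $(p,V,a)$* if there are $\varphi_n$ as in Theorem 3.1.1 (i), and a coordinate square in $V$ centered at $p$, on which no metric $dx^2+(G+\varphi_n)^2dy^2$ has an $a$-admissible immersion. These metrics converge analytically to $g$ on every compact subset of the Fermi chart.

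**Proposition 4.2.1.** *Let $p_1,\dots,p_J$ be distinct points of $\Gamma\cap D_1$, with neighborhoods $V_i$, and let $a\geq1$. Then $g_0$ is an analytic limit on $\overline D_5$ of metrics $g_1$ with the following property. For each $i$, every analytic metric which is sufficiently $C^\infty$-close to $g_1$ on $V_i$ is unstable at $(p_i,V_i,a)$.*

*Proof.* Choose $\ell>0$ so small that, for all metrics near $g_0$, the Fermi square $[-\ell,\ell]^2$ at $p_i$ lies in $V_i$ and carries the bounds $3/4\leq G\leq3/2$ and $|\nabla G|\leq1/2$. On this square $G$ is uniformly bounded in $C^5$, and $\partial_x=T/|T|+O(\ell)$. So, for small $\ell$, $a$-admissibility for $T$ implies $2a$-admissibility for $\partial_x$. This remains true after a $C^1$-small change of $G$. Proposition 1.2.1 now gives $L$ and $r_0$.

Let $\psi$ range over the polynomials of a fixed large degree which vanish at the $p_i$. The curvature of $g_1=e^{2\psi}g_0$ is $e^{-2\psi}(K_0-\Delta_{g_0}\psi)$. Consider the map sending $\psi$ to the $2$-jets of this curvature at the $p_i$. Its differential at $\psi=0$ is given by the $2$-jets of $-\Delta_{g_0}\psi$, and is onto. Hence we can prescribe the jet (2.1) at every $p_i$, with $\psi\to0$ as $(\eta,\varepsilon)\to0$.

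Choose successively $\eta$, $r\leq r_0$ and $\varepsilon$ small. By Proposition 2.3.2, $g_1$ has an island of type $(L,r)$ at each $p_i$, and so do the nearby metrics. Theorem 3.1.1 and Proposition 1.2.1 give the assertion. $\square$

We next show that every $C^2$ immersion is admissible somewhere. Enumerate the rational numbers of $(0,1/2)$ as $q_1,q_2,\dots$, and set
$$E=[0,1/2]\setminus\bigcup_i\,(q_i,\ q_i+2^{-i}q_i^6).$$
We regard $E$ as a subset of $\Gamma$ through the coordinate $X$. It is compact and nowhere dense in $\Gamma$, it contains $0$, and
$$\big|[0,\varrho]\setminus E\big|\leq\varrho^6\qquad(0<\varrho<1/2).\tag{4.2}$$

**Lemma 4.2.2.** *Let $g$ agree with $g_0$ to infinite order on $E$, and let $F$ be a $C^2$ isometric immersion of a neighborhood of $0$. Then $\mathrm{II}(T,T)\neq0$ at points of $E$ arbitrarily close to $0$.*

*Proof.* Suppose that $\mathrm{II}(T,T)=0$ on $E$ near $0$. Since $K=0$ on $E$, the Gauss equation gives $\mathrm{II}(T,\cdot)=0$ there, that is, $\partial_XN=0$. The normal is $C^1$, so (4.2) gives
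$$|N(\varrho,0)-N(0)|\leq C\varrho^6.\tag{4.3}$$

Let $\gamma$ be the short unit speed geodesic from $0$ to $(\varrho,0)$. It is a graph $Y=Y(X)$ with $Y'=O(\varrho)$. The geodesic equation gives $Y''=-1/10+O(\varrho)$, so $Y(X)\geq X(\varrho-X)/40$.

We have $K=\kappa Y^2+O(\varrho^{k})$ along $\gamma$, for every $k$. Hence $K\geq\kappa Y^2/2>0$ on the subarc $\varrho^6\leq X\leq\varrho-\varrho^6$. There $\mathrm{II}$ is definite, with a constant sign. As $\mathrm{II}$ is bounded, the Gauss equation gives $|\mathrm{II}(\gamma',\gamma')|\geq cY^2$ on this subarc.

The function $u=\langle F\circ\gamma,N(0)\rangle$ satisfies $u''=\mathrm{II}(\gamma',\gamma')\langle N,N(0)\rangle$. Therefore $|\int u''|\geq c\varrho^5-C\varrho^6$. But $u'$ vanishes at the first endpoint, and it is $O(\varrho^6)$ at the second one by (4.3). This is impossible for small $\varrho$. $\square$

### 4.3 Non-existence theorem for non-quasianalytic classes

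**Theorem 4.3.1.** *Let $M$ be a non-quasianalytic weight sequence. There exist metrics $g$ on $\overline D_1$, with $\|g-g_E\|_M$ arbitrarily small, such that no neighborhood of $0$ has a $C^2$ isometric immersion in $\mathbb R^3$. Their curvature has the Taylor series of $\kappa Y^2$ at $0$, for some $\kappa>0$.*

*Proof.* By Lemma 4.1.1 (i), $\|g_0-g_E\|_M$ is small when $\kappa$ is. Consider the symmetric $2$-tensors of finite norm with compact support in $D_1\setminus E$, and let $\mathcal K$ be their closure for $\|\cdot\|_M$. This is a Banach space, and its elements vanish to infinite order on $E$. Let $\mathcal G$ be a small open ball about $g_0$ in $g_0+\mathcal K$. It is a Baire space of metrics.

Let $a\geq1$ be an integer, and let $\Omega\Subset D_1$ be a disc with rational center and radius which meets $E$. Denote by $\mathcal G(\Omega,a)$ the set of $g\in\mathcal G$ for which $\Omega$ has an $a$-admissible immersion. It is closed, by Lemma 1.1.2.

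Let us show that it has empty interior. It suffices to approximate a metric $g_0+k\in\mathcal G$ with $k$ compactly supported in $D_1\setminus E$. Since $E$ is nowhere dense in $\Gamma$, there is $p\in\Gamma\cap\Omega$ outside $E\cup\operatorname{supp}k$. Take small discs $p\in V\Subset V'\Subset\Omega$, with $\overline{V'}$ disjoint from $E\cup\operatorname{supp}k$. Let $\zeta$ be given by Lemma 4.1.1 (ii).

Proposition 4.2.1 gives a metric $g_1$, unstable at $(p,V,a)$, with $\|\zeta(g_1-g_0)\|_M$ as small as we wish. By instability there is a metric $g_2$ near $\overline{V'}$, without $a$-admissible immersions of $V$, with $\|\zeta(g_2-g_1)\|_M$ as small as we wish. The metric
$$g_0+k+\zeta(g_2-g_0)$$
equals $g_2$ on $V$. So it lies in $\mathcal G\setminus\mathcal G(\Omega,a)$, arbitrarily close to $g_0+k$.

By Baire's theorem, some $g\in\mathcal G$ lies in none of the countably many sets $\mathcal G(\Omega,a)$. Suppose that $g$ has a $C^2$ isometric immersion near $0$. By Lemma 4.2.2, $\mathrm{II}(T,T)\neq0$ at a point of $E$. By continuity, the immersion is $a$-admissible on a rational disc containing this point, for some $a$. This is a contradiction. $\square$

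**Corollary 4.3.2.** *There is a metric near $0\in\mathbb R^2$ which belongs to every Gevrey class of order greater than $1$ and has no $C^2$ isometric immersion in $\mathbb R^3$ near $0$.*

*Proof.* Take $M_k=k!\prod_{j=1}^k\log^2(e+j)$. $\square$

### 4.4 Uniform estimates characterize the analytic class

We say that $M$ has the *uniform Janet–Cartan property* if there exist $\epsilon,r,C_*>0$ such that every metric $g$ on $\overline D_1$ with $\|g-g_E\|_M<\epsilon$ has an isometric immersion $F:\overline D_r\to\mathbb R^3$ with $\|F\|_{C^3}\leq C_*$.

**Theorem 4.4.1.** *A weight sequence satisfying (4.1) does not have the uniform Janet–Cartan property, even if only real analytic metrics are tested. A regular weight sequence has this property if and only if $\mathcal C^M$ is the analytic class.*

*Proof.* If $(M_k/k!)^{1/k}$ is bounded, the metrics in question extend to a fixed complex neighborhood of $0$, where they are close to $g_E$. The Cauchy–Kovalevskaya proof of the Janet–Cartan theorem then gives a uniform radius and uniform bounds. So only the first assertion needs proof.

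Assume (4.1), and let $\epsilon,r,C_*$ be given. We may shrink $r$. Fix a small $\kappa$ with $\|g_0-g_E\|_M<\epsilon/2$. Let $\Psi_p$ be the Fermi parametrization of $g_0$ at $p$, and let $\square_R=[-R,R]^2$. For $p,p'\in\Gamma\cap D_r$, the map $\Psi_p$ embeds a neighborhood of $\square_3$ in $D_5$, and
$$\overline D_1\subset\Psi_p(\square_2),\qquad\Psi_{p'}(\square_{R-C|p-p'|})\subset\Psi_p(\square_R)\quad(2\leq R\leq3).\tag{4.4}$$
We take $r$ so small that $C\cdot\operatorname{length}(\Gamma\cap D_r)<1/2$.

*(i) Reduction to finitely many points.* The isometric immersions of $(\overline D_r,g_0)$ with a given $C^{2,1}$ bound form a compact set in $C^2$. By Lemma 4.2.2, each of them has $\mathrm{II}(T,T)\neq0$ somewhere on $\Gamma\cap D_r$. A finite covering and Ascoli's theorem therefore give distinct points $p_1,\dots,p_J\in\Gamma\cap D_r$, discs $p_i\in V_i\Subset D_r$ and $a\geq1$ with the following property. If $g$ is $C^1$-close to $g_0$, every isometric immersion of $(\overline D_r,g)$ with $\|F\|_{C^3}\leq C_*$ is $a$-admissible on some $V_i$.

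*(ii) Successive perturbations.* Order the $p_i$ along $\Gamma$. Set $p_0=p_1$, $R_0=3$ and
$$R_i=R_{i-1}-C|p_i-p_{i-1}|-1/(2J),$$
so that $R_i\geq2$. Let $g^{(0)}$ be given by Proposition 4.2.1, very close to $g_0$. We construct by induction analytic metrics $g^{(i)}$ near $\Psi_{p_i}(\square_{R_i})$, without $a$-admissible immersions of any of $V_1,\dots,V_i$.

The metric $g^{(i-1)}$ is close to $g_0$, so its Fermi parametrization at $p_i$ is close to $\Psi_{p_i}$. By (4.4), its image contains $\Psi_{p_i}(\square_{R_i})$. If the previous perturbations were small enough, $g^{(i-1)}$ is unstable at $(p_i,V_i,a)$. Hence it is an analytic limit, on $\Psi_{p_i}(\square_{R_i})$, of metrics without $a$-admissible immersions of $V_i$. Take for $g^{(i)}$ a sufficiently far term of this sequence. By Lemma 1.1.2, the non-existence on $V_1,\dots,V_{i-1}$ is preserved.

By Lemma 4.1.1 (i), we can make $\|g^{(J)}-g_0\|_M$ as small as we wish. In particular $\|g^{(J)}-g_E\|_M<\epsilon$. By step (i), the analytic metric $g^{(J)}$ has no isometric immersion of $\overline D_r$ with $\|F\|_{C^3}\leq C_*$. $\square$
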